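\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}
\def\P{{\mathbb P}}\def\K{{\mathbb K}}\def\MM{{\mathbb M}}
\def\PP{{\mathbf P}}\def\SV{{\mathbf S}}\def\HH{{\mathsf H}}
\def\V{{\mathcal V}}\def\O{{\mathcal O}}\def\L{{\mathcal L}}\def\U{{\mathcal U}}
\def\Log{{\mathcal Log}}\def\one{{\mathbf 1}}\def\m{{\mathfrak m}}
\def\GL{{\rm GL}}\def\SL{{\rm SL}}\def\PGL{{\rm PGL}}\def\Gal{{\rm Gal}}
\def\End{{\rm End}}\def\gr{{\rm gr}}\def\Lie{{\rm Lie}}\def\Hess{{\rm Hess}}
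\def\fsl{{\mathfrak{sl}}}\def\fu{{\mathfrak u}}\def\fg{{\mathfrak g}}

\title{Amplitudes and Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
At rational exponents, the twisted periods of a hyperplane arrangement are periods of a motive whose rank is the beta invariant $\beta$ of the matroid. Fix a prime $\ell$ and a $3$-connected arrangement over a number field, outside two classical families. We show that the Galois representation of this motive is Zariski dense in $\GL_\beta$ for all exponents with $\ell$-power denominator that avoid finitely many walls. The arrangement need not be generic, and it may be rigid.

The proof passes through the Taylor expansion at zero exponents. We show that the Galois group of mixed Tate motives acts on this expansion with Zariski closure containing $\SL_\beta$. For the complete graphic matroid, this is the $\alpha'$-expansion of open string amplitudes. We also show that the Cho--Matsumoto relations generate all algebraic relations among the twisted periods, viewed as functions of the exponents.
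\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $U \subset \P^d$ be the complement of an arrangement of hyperplanes $\{x_e = 0\}$, $e \in E$, with matroid $M$. Aomoto and Gelfand \cite{AK,Gel} attached to $U$ the integrals
$$
\int_\gamma \varphi\, \eta, \qquad \varphi = \prod_{e \in E} x_e^{a_e},
$$
where $\gamma$ is a twisted cycle and $\eta$ is a logarithmic $d$-form. For generic exponents $a$, these integrals fill a square matrix $\PP(a)$ whose size is the beta invariant $\beta(M)$. When $U$ is the moduli space $M_{0,m+1}$, the entries are tree-level open string integrals. Cho and Matsumoto \cite{CM} found quadratic relations between $\PP(a)$ and $\PP(-a)$. Lam \cite{Lam} computed the two intersection forms in these relations from the matroid, and he proposed the study of period matrices as a route to twisted motives for matroids.

When the exponents are rational and $U$ is defined over a number field, there is an actual motive, cut out of the cohomology of a cyclic cover of $U$. The first invariant of a motive is its Galois group. It constrains the algebraic cycles on powers of the motive and, conjecturally, determines all algebraic relations among the periods. The usual way to bound this group from below is to move the arrangement and compute monodromy, as in \cite{DM}. That method describes most members of a family. It does not describe a prescribed arrangement, and the arrangement of string theory does not move at all.

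In this work we keep the arrangement fixed and move the exponents. We find that the Galois group is as large as possible in three settings: for variable $a$, for $a$ infinitesimally close to $0$, and for almost all $a$ with prime power denominator. The last is our main result.

The proof travels from $a = \infty$ to $a = 0$, and then to rational $a$. At infinity, the contiguity relations of $\PP$ degenerate to the scattering equations, and we deduce that their adjoint system is irreducible. We apply this to the single-valued period matrix $\SV$, the analogue of the closed string amplitude, and show that $\SV$ lies in no small algebraic group. The Taylor series of $\SV$ at $0$ is a point of the Galois group of mixed Tate motives, so that group has a large image. By a theorem of Soul\'e, the absolute Galois group then has a large image over the Iwasawa algebra. Finally, we specialize to characters of finite order.

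\section{Main results}
Let $|E| = n$, and let $L \subset \C^E$ be a subspace of dimension $r = d+1$ with matroid $M$. Vectors are multiplied and divided coordinatewise, and $\one$ is the all-ones vector. We write
$$
T = (\C^\times)^E/\C^\times, \qquad U = \P(L) \cap T, \qquad U^\perp = \P(L^\perp) \cap T, \qquad \beta = \beta(M).
$$
The character lattice of $T$ is $\Lambda = \{\lambda \in \Z^E \mid \sum_e \lambda_e = 0\}$, and the exponents $a$ lie in the kinematic space $\Lambda_\C$. Put $a_S = \sum_{e \in S} a_e$ for $S \subseteq E$, and $\omega = d\log\varphi$. Let $\L_a$ be the local system of flat sections of $d + \omega$.

A \emph{progression with ratio $u$} is a subspace $p\langle \one,u,\ldots,u^{m-1}\rangle \subset \C^E$, where $p$ has no zero coordinate and $u$ has distinct coordinates. We call $L$ \emph{Veronese} if it is a progression, and \emph{self-dual} if $L^\perp = gL$ for some $g \in (\C^\times)^E$.

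\begin{definition}
The arrangement $L$ is \emph{unexceptional} if $M$ is $3$-connected, $n \geq 4$, and either $r \in \{2,n-2\}$ or $L$ is neither Veronese nor self-dual.
\end{definition}

Any $n \geq 4$ distinct points of $\P^1$ are unexceptional. So is the realization of the complete graphic matroid $M(K_m)$ for $m \geq 4$, where $U = M_{0,m+1}$ and $\beta = (m-2)!$.

\begin{remark}
The excluded arrangements carry additional structure. A $2$-separation factors the integrals. For a Veronese arrangement the period matrix is an exterior power \cite{IK}. For a self-dual arrangement, Gale duality of hypergeometric integrals \cite{KM} supplies a bilinear form. We do not use these facts.
\end{remark}

\subsection{Rational exponents}
Suppose that $L$ is defined over a number field $k \subset \C$. Fix a prime $\ell$ and an embedding of $\mu_{\ell^\infty}$ in $\bar\Q_\ell^\times$. If $\ell^j a \in \Lambda$, the equation $w^{\ell^j} = \prod_e x_e^{\ell^j a_e}$ defines a $\mu_{\ell^j}$-cover $U_a$ of $U$. Let
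$$
V_a \subset H^d_{\text{\'et}}(U_{a,\bar k},\bar\Q_\ell)
$$
be the eigenspace of the tautological character. It is a representation of $\Gal(\bar k/k(\mu_{\ell^j}))$, and it depends only on the class of $a$ in $\Lambda \otimes \Q_\ell/\Z_\ell$. A \emph{wall} is the subgroup of $\Lambda \otimes \Q_\ell/\Z_\ell$ killed by a nonzero linear form $\Lambda \otimes \Z_\ell \to \Z_\ell$. A wall contains a proportion $O(\ell^{-j})$ of the classes with denominator dividing $\ell^j$.

\begin{theorem}\label{thm:main}
Let $L$ be an unexceptional arrangement over a number field, and let $\ell$ be a prime. For all $a \in \Lambda \otimes \Q_\ell/\Z_\ell$ outside finitely many walls, $V_a$ has dimension $\beta$ and the image of the Galois group is Zariski dense in $\GL(V_a)$.
\end{theorem}

Some walls are needed: at a general point of $a_e = 0$, the representation is an extension of those for the contraction and the deletion of $e$. Since $\GL_\beta$ is connected, the conclusion persists over every finite extension of the base field. Classical invariant theory gives the following.

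\begin{corollary}
For $a$ as in Theorem \ref{thm:main}, the vectors of $V_a^{\otimes p} \otimes (V_a^*)^{\otimes p'}$ fixed by an open subgroup of the Galois group vanish for $p \neq p'$. For $p = p'$ they are spanned by the permutations of the factors.
\end{corollary}

Thus these tensor spaces have only the obvious Tate classes. The motivic Galois group contains the Galois image, so it is $\GL_\beta$ as well.

\begin{example}
For $U = M_{0,5}$, the periods are Gamma factors times values ${}_3F_2(1)$. Away from finitely many walls, the motive has no rank one piece over any number field. For $d = 1$, fix distinct algebraic numbers $z_1,\ldots,z_{n-1}$ with $n \geq 4$. Away from finitely many walls, the Jacobian of $w^{\ell^j} = \prod_i (x-z_i)^{\ell^j a_i}$ does not have complex multiplication.
\end{example}

\subsection{The expansion at zero}
Let $R = \Q[a]$ be the coordinate ring of $\Lambda_\Q$, with maximal ideal $\m$ at the origin. Let $\bar A^\bullet$ be the reduced Orlik--Solomon algebra of $M$, viewed as an algebra of logarithmic forms on $U$. The graded $R$-module
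$$
\HH = (\bar A^d \otimes R)/\omega \wedge (\bar A^{d-1} \otimes R)
$$
has rank $\beta$. Fix $\eta_1,\ldots,\eta_\beta \in \bar A^d$ forming a basis of $\HH \otimes_R \Q(a)$.

The Galois group of mixed Tate motives over $k$ is $\mathbb G_m \ltimes \U$, where $\U$ is prounipotent with graded Lie algebra $\fu = \prod_{j \geq 1} \fu_j$. In Section \ref{sec:motive} we recall how the truncations of $\HH$ arise from mixed Tate motives, whose periods are the Taylor coefficients of $\PP$. As a result, $\fu_j$ acts on $\HH$ by $R$-linear maps of degree $j$.

\begin{theorem}\label{thm:zeta}
Let $L$ be an unexceptional arrangement over a number field. The $\Q(a)$-span of the matrices by which the $\fu_j$ act on $\HH \otimes_R \Q(a)$ contains $\fsl_\beta$.
\end{theorem}

For $M_{0,m+1}$, the Taylor coefficients are multiple zeta values \cite{Ter}. The action of $\fu$ is then the structure that Schlotterer and Stieberger \cite{SS} organized into matrices $M_3,M_5,\ldots$ attached to the odd zeta values; see also \cite{BD1}. Theorem \ref{thm:zeta} says that this action generates all traceless matrices, for every number of particles from five on.

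\subsection{Variable exponents}
Let $\tilde U \to U$ be the pullback of the universal cover of $T$. On $\tilde U$ the function $\varphi$ is single-valued, and it is entire in $a$. A \emph{period matrix} is a matrix
$$
\PP(a) = \Big(\int_{\gamma_j} \varphi\,\eta_i\Big)_{i,j=1}^\beta, \qquad \gamma_j \in H_d(\tilde U,\Z),
$$
whose determinant is not identically zero. Let $\MM$ be the field of meromorphic functions on $\Lambda_\C$. Let $\K = \C(a)$, and let $\mathcal C \subset \MM$ be the field of $\Lambda$-periodic functions.

\begin{theorem}\label{thm:func}
Let $L$ be an unexceptional arrangement over $\C$. The $\beta^2$ entries of $\PP$ are algebraically independent over the field $\K\mathcal C$.
\end{theorem}

For a real arrangement, the matrix $\PP^a$ of \cite{Lam} uses canonical forms and bounded chambers. It differs from $\PP$ by matrices that are rational in the $a_e$ and in the $b_e = \exp(-\pi i a_e)$, and the $b_e$ are algebraic over $\mathcal C$. The twisted period relations of \cite{CM} express $\PP^{-a}$ through the inverse of $\PP^a$. Hence they generate the ideal of all relations among the entries of $\PP^a$ and $\PP^{-a}$ over $\K\mathcal C(b)$.

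\subsection{Relation to earlier work}
The $\ell$-adic interpolation of twisted cohomology goes back to Ihara \cite{Iha} and Anderson \cite{And}, who treated three points on $\P^1$, where $\beta = 1$. Anderson and Ihara \cite{AI} studied more branch points. Brown and Dupont \cite{BD1,BD2} gave motivic and single-valued versions of the Taylor expansions of string amplitudes and Lauricella functions. Our matrix $\SV$ is an instance of their construction, which builds on \cite{Bro}. We know of no earlier determination of the images in Theorems \ref{thm:main} and \ref{thm:zeta}, even for $M_{0,5}$.

Tannakian groups of Mellin transforms were introduced in \cite{GL}, and they govern equidistribution over finite fields \cite{FFK}. The idea of bounding such a group through the monodromy of a Gauss map is due to Kr\"amer \cite{Kra} for abelian varieties; see also \cite{JKLM}. Sections \ref{sec:scat} and \ref{sec:cont} adapt it to our setting. There we use the degeneration of Matsubara-Heo and Telen \cite{MT} and an irreducibility theorem of Denham, Schulze and Walther \cite{DSW}. The branch divisor that appears was studied in \cite{KKT}.

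\subsection{Beyond prime powers}
We do not address the question in \cite{Lam} of period matrices for nonrealizable matroids. Our proof of Theorem \ref{thm:main} does not locate the walls, and it treats one prime at a time.

\begin{problem}
Extend Theorem \ref{thm:main} to arbitrary denominators, and decide whether the walls can be defined by integral linear forms independent of $\ell$.
\end{problem}

\part{Geometry}
\section{Scattering equations}\label{sec:scat}
From now on $M$ is $3$-connected and $n \geq 4$. Then $M$ has no loops, coloops or parallel elements. The minors $M \backslash e$ and $M/e$ are connected, so both terms of $\beta = \beta(M\backslash e) + \beta(M/e)$ are positive.

A point $x \in U$ is a critical point of $\varphi$ exactly when $a/x \in L^\perp$. Thus the solutions of the scattering equations form the fibers of
$$
q: U \times U^\perp \to \P(\Lambda_\C), \qquad (x,y) \mapsto xy.
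$$
For any connected matroid this map is generically finite of degree $\beta(M)$ \cite{OT}. Let $\kappa$ be the function field of $\P(\Lambda_\C)$. Let $x^{(1)},\ldots,x^{(\beta)} \in T(\bar\kappa)$ be the solutions, and let $W$ be their Galois group. It is transitive. The later sections need the following auxiliary result.

\begin{proposition}\label{prop:scat}
If $L$ is unexceptional, then $W = S_\beta$, and the ratios $x^{(i)}/x^{(j)}$ for $i \neq j$ are distinct and of infinite order.
\end{proposition}

\subsection{The boundary}
\begin{lemma}\label{lem:boundary}\
\begin{enumerate}
\item The map $q$ is finite over the complement of the hyperplanes $a_S = 0$, $\emptyset \neq S \subsetneq E$.
\item The function field extension given by $q$ is unramified over these hyperplanes.
\item For $e \neq f$, the function $x_e/x_f$ does not take the same value on all solutions.
\item The ratio of two distinct solutions is not constant.
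\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $(x,y)$ be a point over a field with a valuation $\nu$. Scale $a = xy$ so that $\min_e \nu(a_e) = 0$. Suppose that $S = \{e \mid \nu(x_e) \geq c\}$ is nonempty and proper. A complex linear section of $L \to L|_S$ gives a vector $z$ of $L$ over the valued field with $z|_S = x|_S$ and $\nu(z_e) \geq c$ for all $e$. Then
$$
0 = \sum_e y_ez_e = a_S + \sum_{e \notin S} a_e z_e/x_e,
$$
so $\nu(a_S) > 0$. The same holds for $y$. If all $a_S$ are units, then $x$ and $y$ are therefore integral points of $T$. So $q$ is proper over the stated open set. It is also affine, hence finite.

(2) Let $\nu$ be a normalized discrete valuation of $\C(U \times U^\perp)$ over the hyperplane $a_S = 0$. Scale $x$ and $y$ to have minimal valuation $0$. By the argument above, each of $\nu(x)$ and $\nu(y)$ is a multiple of the indicator vector of $S$ or of $S^c$. If $q$ is regular at the center of $\nu$ on a smooth model, then this center dominates a hyperplane, so it is a divisor and $\nu$ is its order of vanishing.

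Suppose that some $x_ey_e$ is a unit. Then this applies to $\P(L) \times \P(L^\perp)$. The bilinear form $\sum_{e \in S} x_ey_e$ has no repeated factor, so the ramification index is $1$.

Otherwise we may assume that the reductions of $x$ and $y$ have supports $S^c$ and $S$. Both sets have at least two elements, so all $x_ey_e$ have the same valuation. Write
$$
x = x' + tx'', \qquad y = y' + sty''.
$$
Here $x' \in L \cap \C^{S^c}$ and $y' \in L^\perp \cap \C^S$, while $x''$ and $y''$ lie in fixed complements of these subspaces. We normalize each of the four vectors to have minimal valuation $0$. Their projective coordinates, together with $s$ and $t$, form a birational chart with $\nu(t) > 0$ and $\nu(s) = 0$. In this chart $q$ is given by $a = x''y' + sx'y'' + stx''y''$, and it is regular at the center. So $\nu$ is the order of vanishing along $t = 0$. Since $a_S = st\sum_{e \in S} x''_ey''_e$, the index is again $1$.

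(3) The divisors $x_e = 0$ and $y_e = 0$ of $\P(L) \times \P(L^\perp)$ both dominate $a_e = 0$, because $q$ restricts on them to the maps for $M/e$ and $M \backslash e$. The function $x_e/x_f$ has order $1$ on the first and order $0$ on the second. So it does not lie in $\kappa$.

(4) Each solution is a generic point of $U$. A constant ratio $c$ therefore satisfies $cL = L$, and $c = 1$ because $M$ is connected.
\end{proof}

\subsection{Local monodromy}
For $t \in \C^E$, the quadratic form $Q_t(z) = \sum_e t_ez_e^2$ on $L$ has kernel $\{z \in L \mid tz \in L^\perp\}$. The Main Theorem of \cite{DSW} states that, for a $3$-connected matroid of rank at least $2$, the set of $t$ with $\dim\ker Q_t \geq 2$ is irreducible.

\begin{lemma}\label{lem:local}
The branch divisor $\Delta$ of $q$ is irreducible. The monodromy around a general point of $\Delta$ is a product of $\delta \geq 1$ disjoint transpositions $(x,ux)$, all with the same ratio $u$. For each of them, $\ker Q_{a/(ux^2)} = \langle x,ux\rangle$ and $\sum_e a_eu_e^{\pm 2} \neq 0$.
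\end{lemma}
\begin{proof}
The divisor $\Delta$ is nonempty because $\beta \geq 2$. By Lemma \ref{lem:boundary}, $q$ is finite over a general point $a$ of any component. Near a ramification point $(x,y)$ over $a$, it has the form $(z_1,z_2,\ldots) \mapsto (z_1^m,z_2,\ldots)$. So $dq$ has corank one, and its image $yL + xL^\perp$ is the tangent hyperplane of $\Delta$. The annihilator of this image is
$$
(L/x) \cap (L^\perp/y) = \langle \one,v\rangle,
$$
where $v$ is a conormal vector of $\Delta$ at $a$. In particular, $v$ serves for all ramification points over $a$. Also $\ker Q_{y/x} = \langle x,vx\rangle$. Hence the locus where $dq$ has corank one is open in a $\P^1$-bundle over $\{t \in T \mid \dim\ker Q_t = 2\}$. This locus is irreducible, and so is $\Delta$.

We have $\sum a_ev_e^i = 0$ for $i = 0,1,2$. We claim that $\sum a_ev_e^3 \neq 0$. If not, this sum vanishes on the whole corank one locus. Multiplying $x$ and $y$ by $1+cv$, for a small scalar $c$, stays in that locus. It replaces $a$ by $a(1+cv)^2$ and $v$ by $v/(1+cv)$. So $\sum a_ev_e^3/(1+cv_e)$ vanishes identically in $c$, and $\sum a_ev_e^i = 0$ for all $i$. Then $a_S = 0$ for each level set $S$ of $v$, contrary to Lemma \ref{lem:boundary}(2).

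Choose $v$ holomorphically along $\Delta$. By the claim, $(a,s) \mapsto a(1-sv^2)$ gives local coordinates in which $\Delta$ is $s = 0$. At $s = c^2$, each ramification point $x$ gives the two solutions $x(1 \pm cv)$, since $y(1 \mp cv) \in L^\perp$. Thus $m = 2$, and the ratio is always $u = (1+cv)/(1-cv)$. The exponent vector divided by the product of the two solutions is $y/x$, which gives the kernel. Finally,
$$
\sum_e a_e(1-c^2v_e^2)u_e^{\pm2} = \pm 8c^3\sum_e a_ev_e^3 + O(c^4). \qedhere
$$
\end{proof}

We call the conjugates of this monodromy \emph{reflections}, and the conjugates of $u^{\pm1}$ \emph{roots}. Projective space is simply connected, so the reflections generate $W$. Every root has distinct coordinates. Indeed, if $u_e = u_f$ for one root, then this holds for all roots, and $x_e/x_f$ is the same for all solutions.

\subsection{Progressions}
\begin{lemma}\label{lem:prog}
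Let $u$ have distinct coordinates. Let $N \subsetneq \C^E$ be a subspace of dimension $m$ containing a vector with no zero coordinate.
\begin{enumerate}
\item We have $\dim(N+uN) \geq m+1$.
\item If equality holds and $N$ contains no coordinate vector, then $N$ is a progression with ratio $u$.
\item If $N$ is a progression with ratio $u$, then so is $N^\perp$.
\item Any invertible fractional linear function of a ratio of $N$, finite on $E$, is again a ratio. If $2 \leq m \leq n-2$, then any two ratios are related in this way.
\end{enumerate}
\end{lemma}
\begin{proof}
The $u$-stable subspaces are the coordinate subspaces, which gives (1). For (2), the successive conditions $up,\ldots,u^{m-1}p \in N$ each impose at most one linear condition on $p \in N$. So some $p \neq 0$ satisfies them all. The vectors $p,\ldots,u^{m-1}p$ are independent, since otherwise they span a $u$-stable subspace of $N$. Part (3) follows from the identities $\sum_e u_e^i/\prod_{f \neq e}(u_e-u_f) = 0$ for $i \leq n-2$. The first half of (4) follows by clearing denominators. The second half is the uniqueness of the rational normal curve through $m+2$ points of $\P^{m-1}$ in general position.
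\end{proof}

Work near a general $a$, so that the solutions are holomorphic and all ranks below are locally constant. The space
$$
\mathcal Q = \Big\{h \in \C^E \;\Big|\; \sum_e a_eh_e = 0\Big\}\Big/\C\one
$$
has the nondegenerate form $\langle h,h'\rangle = \sum_e a_eh_eh'_e$. If $x$ is a solution for $L$, then $y = a/x$ is a solution for $L^\perp$. Let $T_x$ and $T_y$ be the images of $L/x$ and $L^\perp/y$ in $\mathcal Q$. Since $q$ is \'etale at $(x,y)$, we have an orthogonal decomposition $\mathcal Q = T_x \oplus T_y$.

Let $c$ be a product of integer powers of solutions for $L$ and $L^\perp$. Define $D_c \in \End(\mathcal Q)$ by letting $D_ch$ be the derivative of $\log c$ in the direction $ah$. Differentiating $xy = a$ shows that $D_x$ and $D_y$ are the orthogonal projections onto $T_x$ and $T_y$. So $D_c$ is self-adjoint. Let $N_c \subset \C^E$ be the preimage of $\ker D_c$. It contains $\one$ and no coordinate vector.

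\begin{lemma}\label{lem:key}
Let $u$ be a root whose reflection exchanges $x$ and $ux$. Suppose that $z$ and $uz$ are both solutions for $L$, or both solutions for $L^\perp$. Put $c = z/x$. Then $N_c$ is a progression with ratio $u$, of dimension at least $3$.
\end{lemma}
\begin{proof}
We have $u \in T_x \cap T_z$ and $u^{-1} \in T_{a/x} \cap T_{a/z}$, so $N_c$ contains $\one,u,u^{-1}$. The four operators $D_x$, $D_x+D_u$, $D_x+D_c$ and $D_x+D_u+D_c$ are idempotent. The alternating sum of their squares gives $D_uD_c + D_cD_u = 0$. Hence $D_u$ preserves $\ker D_c$.

We claim that $1+D_u = D_{ux} + D_{a/x}$ has kernel of dimension at most one. By Lemma \ref{lem:local},
$$
T_{ux} \cap T_{a/x} = \C u^{-1}, \qquad T_x \cap T_{a/(ux)} = \C u, \qquad \langle u^{-1},u^{-1}\rangle \neq 0.
$$
For $h$ in the kernel, $f = D_{ux}h = -D_{a/x}h$ is a multiple of $u^{-1}$. Its pairing with $u^{-1}$ equals both $\langle h,u^{-1}\rangle$ and $-\langle h,u^{-1}\rangle$. So $f = 0$ and $h \in \C u$, proving the claim.

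Consider $\sigma(a) = \sum_e a_e\log c_e$. The scattering equations give $d\sigma = \sum_e \log c_e\,da_e$. So the Hessian of $\sigma$ has kernel $aN_c$, and the vector field $X = au$ lies in this kernel everywhere. Let $Y$ and $Z$ be constant vectors, with $Y$ in the kernel at $a$. Differentiating $\Hess(X,\cdot) = 0$ and using the symmetry of third derivatives, we get
$$
\Hess(\partial_YX,Z) = -\sigma'''(X,Y,Z) = \Hess(\partial_ZX,Y) = 0.
$$
For $Y = ah$ we have $\partial_YX = au\,h'$, where $h'$ lifts $(1+D_u)h$. Thus multiplication by $u$ sends the preimage of $(1+D_u)\ker D_c$ into $N_c$. This preimage has codimension at most one in $N_c$. Now apply Lemma \ref{lem:prog}(2).
\end{proof}

\begin{lemma}\label{lem:ver}
Let $u$ be a root. If $N_u$ is a progression with ratio $u$, of dimension at least $2$, then $L$ is Veronese.
\end{lemma}
\begin{proof}
Let the reflection exchange $x$ and $ux$, and put $y = a/(ux)$. Define
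$$
K = L \cap u^{-1}L \ni x, \qquad K' = L^\perp \cap u^{-1}L^\perp \ni y.
$$
Their dimensions are $s = r-j$ and $s' = n-r-j$, where $j \geq 1$ is the rank of $u: L \to \C^E/L$. The kernel of $D_u = D_{ux} - D_x$ is $(T_x \cap T_{ux}) \oplus (T_y \cap T_{uy})$. So $N_u = K/x + K'/y$, and the progression $N = (a/u)N_u$ has dimension $s+s'-1$. Since $D_u$ is self-adjoint, $N$ is the annihilator of $u$ and all its first derivatives $\dot u$.

The derivative of a linear map of locally constant rank sends its kernel into its image. Apply this to $L^2 \to \C^E$, $(z_0,z_1) \mapsto z_0+uz_1$, whose image has annihilator $K'$. We get $KK' \subseteq N$, and hence $KN^\perp \subseteq (K')^\perp$. Now $N^\perp$ is a progression of dimension $2j+1$, so
$$
\dim(K+uK+\cdots+u^{2j}K) \leq n-s' = s+2j.
$$
By Lemma \ref{lem:prog}, each of the $2j$ steps raises the dimension by exactly one, and $K$ is a progression with ratio $u$. By symmetry, so is $K'$. Replacing $L$ by $L^\perp$ if needed, assume that $s' \geq 2$. Then $K'_2 = K' \cap u^{-1}K'$ is a progression of dimension $s'-1$.

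Next consider $\Psi: L^3 \to \C^E$, $(z_0,z_1,z_2) \mapsto z_0+uz_1+u^2z_2$. Its image has annihilator $K'_2$. Differentiating gives $JK'_2 \subseteq N$, where
$$
J = \{z_1+2uz_2 \mid (z_0,z_1,z_2) \in \ker\Psi\} \supseteq K.
$$
We have $\dim\ker\Psi = 3r-n+s'-1$. The surjection $\ker\Psi \to J$ has kernel isomorphic to $K \cap u^{-1}K$, of dimension $s-1$. So $\dim J = r$. Lemma \ref{lem:prog}(1) now gives
$$
r+s'-2 \leq \dim JK'_2 \leq s+s'-1.
$$
Thus $j = 1$, and $L$ is a progression by Lemma \ref{lem:prog}(2).
\end{proof}

\subsection{Proof of Proposition \ref{prop:scat}}
Suppose that $r \in \{2,n-2\}$. Then $L$ and $L^\perp$ are progressions, and $q$ is multiplication of polynomials. The solutions correspond to the roots of a generic polynomial of degree $n-2$, so $W = S_\beta$.

Now suppose that $L$ is neither Veronese nor self-dual. If $\delta = 1$, then $W$ is transitive and generated by transpositions, so $W = S_\beta$. Assume that $\delta \geq 2$.

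The solutions generate a lattice in $T(\bar\kappa)/T(\C)$, which we write additively. Their classes are distinct by Lemma \ref{lem:boundary}(4). Choose a $W$-invariant inner product in which the class $\alpha$ of a root $u$ has $(\alpha,\alpha) = 2$. By Lemma \ref{lem:local}, the corresponding reflection moves the class $w$ of each solution by $0$ or $\pm\alpha$. So it is the orthogonal reflection in $\alpha$, and $(w,\alpha) \in \{0,\pm1\}$. Thus $W$ is a finite reflection group.

As $\delta \geq 2$, there are classes $w \neq w'$ with $(w,\alpha) = (w',\alpha) = -1$. Distinct points of one orbit lie in no common closed chamber. So some root $v$, with class $\gamma$, has $(w,\gamma) = -1$ and $(w',\gamma) = 1$. Then $w+\gamma$ and $w'-\gamma$ are classes of solutions, and pairing them with $\alpha$ shows that $(\gamma,\alpha) = 0$. If $x$ is the solution of class $w$, we obtain four solutions
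$$
x, \quad ux, \quad vx, \quad uvx.
$$

Put $z = a/(uvx)$ and $g = z/x$. Then $z,uz,vz$ are solutions for $L^\perp$. By Lemma \ref{lem:key}, $N_g$ is a progression with ratio $u$ and also with ratio $v$. If $\dim N_g = n-1$, then $g$ is constant. Since $x$ and $z$ are generic points of $U$ and $U^\perp$, this gives $L^\perp = gL$, which is excluded. So $3 \leq \dim N_g \leq n-2$, and $v$ is a fractional linear function of $u$.

Apply Lemma \ref{lem:key} again, with the root $v$ and $c = u$. It shows that $N_u$ is a progression with ratio $v$, and hence with ratio $u$. By Lemma \ref{lem:ver}, $L$ is Veronese, a contradiction. Thus $W = S_\beta$.

Finally, the multiplicative relations among the ratios form an $S_\beta$-stable subgroup of the lattice of vectors in $\Z^\beta$ with sum zero. This lattice is irreducible over $\Q$. A nontrivial relation would therefore make all ratios torsion, contrary to Lemma \ref{lem:boundary}(4). \qed

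\part{Analysis}
For the rest of the paper, $L$ is unexceptional.

\section{Contiguity relations}\label{sec:cont}
A \emph{difference module} is a finite-dimensional $\K$-vector space with an action of $\Lambda$ that is semilinear for the shifts $a \mapsto a+\lambda$. Our example is
$$
\V = H^d(\Omega^\bullet(U) \otimes \K,\ d+\omega), \qquad \sigma_\lambda(\eta(a)) = x^\lambda\eta(a+\lambda).
$$
It has dimension $\beta$ \cite{MT}, and $\eta_1,\ldots,\eta_\beta$ is a basis by \cite{ESV}. We record a map by the matrix whose $i$-th row holds the coordinates of the image of $\eta_i$. If $C_\lambda \in \GL_\beta(\K)$ is the matrix of $\sigma_\lambda$, then
\begin{equation}\label{eq:cont}
\PP(a+\lambda) = C_\lambda(a)\PP(a).
\end{equation}
The induced action on $\End(\V)$ sends a matrix $X(a)$ to $C_\lambda^{-1}X(a+\lambda)C_\lambda$.

\subsection{Characters at infinity}
Let $\O \subset \K$ be the ring of rational functions of degree at most $0$. It is a discrete valuation ring with uniformizer $\hbar = 1/a_0$, for a fixed $0 \in E$. Its residue field is $\kappa$, on which the shifts act trivially.

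If a difference module has a $\Lambda$-stable $\O$-lattice, then $\Lambda$ acts linearly on the reduction. The characters that occur, viewed in $T(\bar\kappa)$, are its \emph{characters at infinity}. As a multiset they do not depend on the lattice. They are additive in exact sequences and multiplicative under tensor products. The next lemma is a version of the degeneration in \cite{MT}.

\begin{lemma}\label{lem:lattice}
The module $\V$ has a stable lattice $\V_\O$ whose reduction is one-dimensional over the field $\kappa' = \C(U \times U^\perp)$, with $\lambda$ acting by $x^\lambda$. So its characters at infinity are $x^{(1)},\ldots,x^{(\beta)}$.
\end{lemma}
\begin{proof}
Let $\V_\O$ be the top cohomology of $(\Omega^\bullet(U) \otimes \O,\ \hbar d+\hbar\omega)$. Modulo $\hbar$, this is the Koszul complex of the scattering equations over $\kappa$. Their zero scheme is ${\rm Spec}\,\kappa'$, so the Koszul complex is exact below degree $d$. Hence $\V_\O$ is torsion-free, with the stated reduction.

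Lift a $\kappa$-basis of the reduction. The $\beta$ lifts are independent, so they form a basis of $\V$. An element of $\V_\O$ with a non-integral coordinate would give a relation modulo $\hbar$. So the lifts form an $\O$-basis. Stability and the action of $\lambda$ follow from the formula for $\sigma_\lambda$.
\end{proof}

\begin{proposition}\label{prop:adj}
The difference module $\End_0(\V)$ of traceless endomorphisms is irreducible.
\end{proposition}
\begin{proof}
Over $\bar\kappa$, the reduction of $\End(\V_\O)$ is spanned by matrix units $E_{ij}$ with characters $x^{(i)}/x^{(j)}$. By Proposition \ref{prop:scat}, the characters with $i \neq j$ are distinct, nontrivial and Galois conjugate. So the reduction of a submodule either contains all these $E_{ij}$ or lies in the diagonal subalgebra $\kappa'$.

Suppose that $\End_0(\V)$ has a nonzero proper submodule. This submodule or its orthogonal complement for the trace form is then a nonzero submodule $\mathcal D \subset \End_0(\V)$ with only trivial characters at infinity. The $\K$-algebra $\mathcal A$ generated by $\mathcal D$ is a quotient of a sum of tensor powers of $\mathcal D$. It too has only trivial characters, so its reduction is a subfield of $\kappa'$. Lifting a primitive element and using Nakayama's lemma, we see that $\mathcal A$ is a field.

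The shifts extend to $\mathcal A$. So the branch divisor of $\mathcal A/\K$ in the affine space $\Lambda_\C$ is invariant under $\Lambda$, and must be empty. Affine space is simply connected, so $\mathcal A = \K$. This contradicts $0 \neq \mathcal D \subset \End_0(\V)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:func}}
We use Picard--Vessiot theory; see \cite{vPS}, and \cite{AM} for several shifts. Let $\K[Y,\det Y^{-1}]$ carry the action $Y \mapsto C_\lambda Y$. Its quotient by a maximal difference ideal is the coordinate ring of a torsor under an algebraic group $G \subseteq \GL_\beta(\C)$. The representations of $G$ correspond to the subquotients of tensor constructions on $\V$.

By Proposition \ref{prop:adj}, $G$ acts irreducibly on $\fsl_\beta$. Its image in $\PGL_\beta$ is infinite, because the tensor powers of $\End(\V)$ have infinitely many characters at infinity. The Lie algebra of this image is then a nonzero subrepresentation, so $G \supseteq \SL_\beta$. The character of $\det\V$ is $c = \prod_i x^{(i)}$. It has infinite order, since $D_c$ has trace $\beta d > 0$. Hence $G = \GL_\beta$.

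Thus $\K[Y,\det Y^{-1}]$ is a simple difference ring with constants $\C$. It remains simple after tensoring with the field of constants $\mathcal C$. By \eqref{eq:cont}, $Y \mapsto \PP$ is an equivariant map from this tensor product to $\MM$, so it is injective. \qed

\section{The single-valued period matrix}
We use two standard facts. First, if $a_S \notin \Z$ for all proper nonempty flats $S$, then the twisted (co)homology of an arrangement complement is concentrated in top degree, where its dimension is the beta invariant; see \cite{Lam}. Second, suppose that $H_p(U,\L_a^\vee) = 0$ for $p < d$. Then the chain complex of $\tilde U$, localized at the corresponding character, is split exact below degree $d$. So cycles on $\tilde U$ span $H_d(U,\L_a^\vee)$. In particular, period matrices exist.

For $f \in \MM$, put $f^*(a) = \overline{f(-\bar a)}$.

\begin{definition}
The \emph{single-valued period matrix} is $\SV = (-1)^d\,\PP^*\PP^{-1} \in \GL_\beta(\MM)$.
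\end{definition}

Changing the cycles multiplies $\PP$ on the right by a matrix over $\Q(e^{2\pi i a_e} \mid e \in E)$. This field is fixed by $*$, so $\SV$ does not depend on the cycles. From \eqref{eq:cont} we get
\begin{equation}\label{eq:svshift}
\SV(a+\lambda) = C_{-\lambda}^*\,\SV(a)\,C_\lambda^{-1}.
\end{equation}

\begin{lemma}\label{lem:notrational}
The matrix $\SV$ is not a meromorphic scalar times a matrix in $\GL_\beta(\K)$.
\end{lemma}
\begin{proof}
Fix $e \in E$. Let $a$ be a very general point of the hyperplane $a_e = m$, where $m \in \Z$ and $|m|$ is large. Then the $\eta_i$ form a basis of the fiber of $\HH$ at $a$. Let $U'$ be the complement of the hyperplanes other than $e$, and let $Z = U' \setminus U$. The local system $\L_a$ extends to $U'$. The first fact above applies to $U'$ and to $Z$. The Gysin sequence then shows that $H^p(U,\L_a) = 0$ for $p < d$, and that
$$
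H^d(U',\L_a) \to H^d(U,\L_a)
$$
is injective, with image of dimension $\beta(M \backslash e)$.

On the wonderful compactification, the sheaves of logarithmic forms have no higher cohomology \cite{ESV}. So the fiber of $\HH$ at $a$ is the $d$-th hypercohomology of the logarithmic de Rham complex. Locally this complex is an exterior product of the complexes $t\partial_t+c: \C\{t\} \to \C\{t\}$, where $c$ is the residue along a boundary divisor; compare \cite{EV}. Such a complex is acyclic unless $c$ is a nonpositive integer. In that case it computes the cohomology of the punctured disk. All residues other than $a_e$ are non-integral. Hence the fiber of $\HH$ is $H^d(U,\L_a)$ if $m < 0$, and it is $H^d(U',Z;\L_a)$ if $m > 0$. The latter group surjects onto $H^d(U',\L_a)$, because $Z$ is affine of dimension $d-1$.

Take $m < 0$, and choose integral cycles $\gamma_j$ giving a basis of twisted homology at $a$. By complex conjugation, they also give a basis at $-\bar a$. Then $\PP(a)$ is invertible, while $\PP(-\bar a)$ has rank $\beta(M \backslash e)$. So $\SV$ is holomorphic at $a$, of rank strictly between $0$ and $\beta$.

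On the other hand, a matrix in $\GL_\beta(\K)$ is regular and invertible at $a$ once $|m|$ is large. A scalar multiple of it that is holomorphic at $a$ is zero or invertible there.
\end{proof}

\begin{proposition}\label{prop:sv}
Let $G \subseteq \GL_\beta$ be an algebraic subgroup over $\K$ with $\SV \in G(\MM)$. Then $G \supseteq \SL_\beta$.
\end{proposition}
\begin{proof}
Let $Z \subseteq G$ be the Zariski closure of $\SV$ over $\K$. It is geometrically irreducible, since $\K$ is algebraically closed in $\MM$. So $Z^{-1}Z$ generates a closed connected subgroup $H \subseteq G$, defined over $\K$. By \eqref{eq:svshift}, the shift of $Z$ by $\lambda$ is $C_{-\lambda}^*ZC_\lambda^{-1}$. Hence the shift of $H$ is $C_\lambda HC_\lambda^{-1}$, and $\Lie\, H$ is a difference submodule of $\End(\V)$.

If $\Lie\, H$ consisted of scalars, then $Z$ would map to a single $\K$-point of $\PGL_\beta$, contrary to Lemma \ref{lem:notrational}. By Proposition \ref{prop:adj}, $\Lie\, H$ therefore projects onto $\fsl_\beta$. Taking commutators, it contains $\fsl_\beta$.
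\end{proof}

\part{Arithmetic}
We now assume that $L$ is defined over a number field $k \subset \C$.

\section{The motive of the Taylor expansion}\label{sec:motive}
\subsection{Mixed Tate motives}
We recall the following from \cite{Lev,DG}. The triangulated category of motives over $k$ generated by the $\Q(j)$ has a $t$-structure whose heart ${\rm MT}(k)$ is Tannakian. Its canonical fiber functor is
$$
\gr(X) = \bigoplus_j {\rm Hom}(\Q(j),\gr^W_{-2j}X),
$$
with automorphism group $\mathbb G_m \ltimes \U$. We have ${\rm Hom}(\U,\mathbb G_a) = \bigoplus_{j \geq 1} K_{2j-1}(k) \otimes \Q$. The Hodge and $\ell$-adic realizations are exact tensor functors on ${\rm MT}(k)$. They come from realizations of motivic sheaves that commute with direct images \cite{CD,Tub}.

\subsection{The logarithm sheaf}
The Kummer motive on $T$ is an extension $\mathcal K$ of $\Q$ by $\Lambda^\vee \otimes \Q(1)$. Put $\Log_m = {\rm Sym}^m\mathcal K$. There are natural maps $\Log_m \to \Log_{m-1}$ and $\Lambda^\vee(1) \otimes \Log_{m-1} \to \Log_m$. We refer to \cite{HK} for these objects and their realizations.

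The Hodge realization of $\Log_m$ is the trivial bundle with fiber $(R/\m^{m+1}) \otimes \C$ and connection $d+\omega$. Polynomials of degree $j$ have type $(-j,-j)$. The rational flat sections are $f(2\pi i a)\varphi^{-1}$ for $f \in R$. The two maps above are truncation and multiplication.

Let $\pi: U \to {\rm Spec}\,k$. The motive $\pi_*\Q$ is mixed Tate, by induction using deletion and contraction. Since $\Log_m$ is an iterated extension of Tate twists, we obtain objects
$$
\mathbf H_m = H^d(\pi_*(\Log_m|_U)) \in {\rm MT}(k).
$$

\begin{lemma}\label{lem:gr}
We have $\gr(\mathbf H_m) = \HH/\m^{m+1}\HH$, compatibly with truncation and multiplication. The comparison with Betti cohomology sends a form to its de Rham class.
\end{lemma}
\begin{proof}
Logarithmic forms compute $H^\bullet(U,\C)$. By induction on $m$, the complex $(\bar A^\bullet \otimes (R/\m^{m+1}) \otimes \C,\ \omega)$ computes the cohomology of $\Log_m$. Its top cohomology is $(\HH/\m^{m+1}\HH) \otimes \C$. The piece of degree $j$ lies in $F^{d-j} \cap W_{2(d-j)}$. These pieces span, so they give the canonical splitting of the mixed Hodge structure, which is $\gr(\mathbf H_m) \otimes \C$. The rational structures agree in degree $0$, where the motive is $H^d(U) = \bar A^d \otimes \Q(-d)$. They agree in all degrees because multiplication is motivic and $\HH$ is generated in degree $0$.
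\end{proof}

The group $\U$ acts trivially on $\Lambda^\vee(1)$. So it acts $R$-linearly on the completion of $\HH$, and $\fu_j$ raises degrees by $j$. In the basis $\eta_i$, an element of $\fu_j$ has a matrix of homogeneous rational functions of degree $j$.

\subsection{Proof of Theorem \ref{thm:zeta}}
The fiber functor $\gr \otimes \C$ has two complex conjugations. One comes from $\gr$, and the other from Betti cohomology. Their composite is a $\C$-linear tensor automorphism acting on $\Q(j)$ by $(-1)^j$. Up to the element $-1 \in \mathbb G_m$, it is therefore an element $s \in \U(\C)$. In particular, the Betti conjugate of the class of $\eta_i$ is $(-1)^d s(\eta_i)$.

For $\gamma \in H_d(\tilde U,\Z)$, the map $\eta \mapsto \int_\gamma\varphi\eta$ is a $\C[[a]]$-linear map from the completion of $\HH \otimes \C$ to $\C[[a]]$. It takes real Betti classes to $\R[[2\pi i a]]$, which is the fixed ring of $*$. So it intertwines Betti conjugation with $*$. The matrix of $s$ thus satisfies $(-1)^d s\,\PP = \PP^*$. In other words, it is the expansion of $\SV$ at $a = 0$.

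Identify $\kappa$ with the field of rational functions of degree $0$, and embed the fraction field of $\C[[a]]$ in $\kappa((a_0))$. Let $\fg \subseteq \mathfrak{gl}_\beta(\kappa)$ be the span of the matrices $a_0^{-j}\xi$ for $\xi \in \fu_j$ and $j \geq 1$. It is a Lie algebra. Let $G$ be the smallest algebraic subgroup over $\kappa$ whose Lie algebra contains $\fg$.

The matrix of $\log s$ lies in $a_0\,\fg[[a_0]]$, so its exponential $\SV$ lies in $G(\kappa[[a_0]])$. By Proposition \ref{prop:sv}, $G \supseteq \SL_\beta$. A Lie algebra and its algebraic hull have the same derived algebra, by a theorem of Chevalley. Hence $\fg \supseteq \fsl_\beta$. The matrices of the $\fu_j$ are defined over $\Q(a)$, and the theorem follows. \qed

\section{Specialization to rational exponents}
Let $k_\infty = k(\mu_{\ell^\infty})$ and $\Gamma = \Gal(\bar k/k_\infty)$. Fix a generator of $\Z_\ell(1)$.

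\subsection{The Iwasawa module}
Let $\mathcal R = \Z_\ell[[\Lambda^\vee \otimes \Z_\ell(1)]]$, a power series ring in $n-1$ variables. The $\ell$-power isogenies of $T$ define a rank one $\mathcal R$-local system $\mathcal E$ on $T_{k_\infty}$. Put
$$
\mathcal N = H^d_{\text{\'et}}(U_{\bar k},\mathcal E).
$$
The group $\Gamma$ acts $\mathcal R$-linearly on $\mathcal N$. The affine variety $U$ has the homotopy type of a finite complex of dimension $d$. By comparison with singular cohomology, $\mathcal N$ is finitely generated and its formation commutes with change of coefficients. We use two such changes.

First, the finite order characters of $\Lambda^\vee \otimes \Z_\ell(1)$ are indexed by $a \in \Lambda \otimes \Q_\ell/\Z_\ell$. They give maps $\chi_a: \mathcal R \to \bar\Q_\ell$, and we choose the sign of the indexing so that
\begin{equation}\label{eq:spec}
\mathcal N \otimes_{\mathcal R,\chi_a} \bar\Q_\ell = V_a.
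\end{equation}
Second, the exponential embeds $\mathcal R$ in $\Q_\ell[[a]]$. Modulo $\m^{m+1}$, the sheaf $\mathcal E$ becomes the $\ell$-adic realization of $\Log_m$. The $\ell$-adic fiber functor on ${\rm MT}(k)$ is isomorphic to $\gr \otimes \Q_\ell$, since torsors under $\mathbb G_m \ltimes \U$ over a field are trivial. By Lemma \ref{lem:gr}, we obtain
\begin{equation}\label{eq:formal}
\mathcal N \otimes_{\mathcal R} \Q_\ell[[a]] \cong \HH \otimes_R \Q_\ell[[a]],
\end{equation}
where $\Gamma$ acts on the right through a homomorphism $\Gamma \to \U(\Q_\ell)$. In particular, $\mathcal N$ has rank $\beta$.

\begin{lemma}\label{lem:dense}
The image of $\Gamma$ is Zariski dense in $\U_{\Q_\ell}$.
\end{lemma}
\begin{proof}
This is well known; compare \cite{HM}. Since $\U$ is prounipotent, it suffices to show that no nonzero homomorphism $\U_{\Q_\ell} \to \mathbb G_a$ vanishes on $\Gamma$. The regulator
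$$
K_{2j-1}(k) \otimes \Q_\ell \to H^1(k,\Q_\ell(j))
$$
is injective, by Kummer theory for $j = 1$ and by Soul\'e \cite{Sou} for $j \geq 2$. Restriction to $\Gamma$ is injective because $H^1(k_\infty/k,\Q_\ell(j)) = 0$. The images for different $j$ lie in different eigenspaces of $\Gal(k_\infty/k)$ on ${\rm Hom}(\Gamma,\Q_\ell)$, so they are independent.
\end{proof}

\begin{proposition}\label{prop:iwasawa}
The Zariski closure of $\Gamma$ in $\GL(\mathcal N \otimes {\rm Frac}\,\mathcal R)$ contains $\SL_\beta$.
\end{proposition}
\begin{proof}
Let $\kappa_\ell$ be the field of degree $0$ functions in $\Q_\ell(a)$. Zariski closure commutes with extension of scalars. So we may use \eqref{eq:formal} and compute the closure $G$ over $\kappa_\ell((a_0))$, in the basis $\eta_i$.

An element $g \in \U(\Q_\ell)$ has a matrix $\rho(g)$ over $\kappa_\ell[[a_0]]$. Each coefficient of this series is a finite $\kappa_\ell$-linear combination of regular functions of $g$. The same then holds for $F(\rho(g))$, where $F$ is any polynomial over $\kappa_\ell((a_0))$. If $F$ vanishes on $\rho(\Gamma)$, then by Lemma \ref{lem:dense} it vanishes on $\rho(\U)$ identically. Differentiating along one-parameter subgroups, we find that $\Lie\, G$ contains the matrices of all the $\fu_j$. Now apply Theorem \ref{thm:zeta}.
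\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Choose $f_0 \neq 0$ in $\mathcal R$ such that $\mathcal N[1/f_0]$ is free of rank $\beta$. By Jordan's theorem, there is an integer $J \geq 1$ such that $J$-th powers commute in every finite subgroup of $\PGL_\beta(\bar\Q_\ell)$. Proposition \ref{prop:iwasawa} gives two statements over ${\rm Frac}\,\mathcal R$.
\begin{enumerate}
\item The adjoint actions of finitely many elements of $\Gamma$ span $\End(\fsl_\beta)$. This uses Burnside's theorem.
\item There are two elements of $\Gamma$ whose $J$-th powers do not commute in $\PGL_\beta$.
\end{enumerate}
Each statement is witnessed by a nonzero element of $\mathcal R[1/f_0]$. Let $f \in \mathcal R$ be the product of $f_0$ and the numerators of these two elements.

Suppose that $\chi_a(f) \neq 0$. By \eqref{eq:spec}, $V_a$ has dimension $\beta$, and (1) and (2) hold for $V_a$. By (2), the closure of $\Gamma$ in $\PGL(V_a)$ is infinite. Its Lie algebra is a nonzero subrepresentation of $\fsl_\beta$, so it equals $\fsl_\beta$ by (1). Thus the closure of $\Gamma$ in $\GL(V_a)$ contains $\SL(V_a)$.

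The space $V_a$ is a summand of $H^d$ of a smooth variety, so its Frobenius weights are at least $d > 0$ \cite{Del}. Hence $\det V_a$ has infinite order on $\Gal(\bar k/k(\mu_{\ell^j}))$. The image of this group is therefore Zariski dense in $\GL(V_a)$.

It remains to describe the zeros of $f$. By a theorem of Monsky \cite{Mon}, the finite order characters that kill a nonzero element of $\mathcal R$ lie in finitely many sets of the form $\{\chi \mid \chi(\tau) = \zeta\}$. Here $\tau$ is a nonzero element of $\Lambda^\vee \otimes \Z_\ell(1)$, and $\zeta$ is a root of unity of order $\ell^i$ for some $i$. Such a set lies in the wall defined by $\ell^i\tau$. \qed

\end{document}
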